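\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bE}{\mathbf E}
\newcommand{\dd}{\mathrm d}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title[A differentiable sphere theorem for Finsler metrics]{A differentiable sphere theorem for quarter-pinched Finsler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

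\begin{document}

\begin{abstract}
We prove that a compact, simply connected, reversible Finsler manifold of even dimension with flag curvature $1/4<K\le 1$ is diffeomorphic to the standard sphere, and that in odd dimensions such a manifold bounds a parallelizable manifold. The pinching constant is optimal, and no restriction is placed on the Cartan tensor or on any other non-Riemannian quantity.
\end{abstract}

\maketitle

\section{Introduction}

Our aim here is to prove that, in even dimensions, the differentiable sphere theorem holds for \emph{reversible Finsler metrics}, with the same pinching constant as in Riemannian geometry. The classical theorem of Rauch, Berger and Klingenberg says that a compact, simply connected Riemannian manifold with sectional curvature $1/4<K\le1$ is homeomorphic to a sphere. Exotic spheres were first excluded under a much stronger pinching (see D.~Gromoll \cite{Gromoll}). Some of them were excluded at the constant $1/4$ by M.~Weiss \cite{Weiss} (see also \cite{GW}), and all of them by S.~Brendle and R.~Schoen \cite{BS}, by means of the Ricci flow.

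How much of this survives for a Finsler metric, whose flag curvature controls only the Jacobi equation along each geodesic? The topological theorem does, as was shown by P.~Dazord \cite{Dazord} for reversible metrics and by H.-B.~Rademacher \cite{Rademacher} in general, with a constant depending on the reversibility. The differentiable statements known to us, such as that of J.~Kern \cite{Kern}, require in addition that the metric be nearly Riemannian; the sphere theorems of \cite{Kondo} also concern a restricted class of metrics. We assume only that the metric is reversible and that $1/4<K\le1$. We then show (Theorem \ref{thm:main}) that the manifold, if compact and simply connected, bounds a parallelizable manifold. In even dimensions this leaves only the standard sphere. In odd dimensions our answer is partial: it leaves the Kervaire sphere, and those spheres of odd order which bound parallelizable manifolds.

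As in \cite{Weiss}, the plan is to write the manifold as a union of two discs in a way that depends smoothly on the centre of the first disc, and then to ask which exotic spheres allow this. Two difficulties have to be dealt with. The first is geometric. In the Riemannian case the second disc is produced by Toponogov's theorem or by the convexity of the complement of a large ball, and flag curvature bounds provide neither. In particular, we do not know that two large balls with distant centres cover the manifold. We therefore study the components of the uncovered set, which we call \emph{lenses}. All the lenses together form a manifold with boundary, much like the Stein factorization of a special generic map \cite{BdR,Saeki}. This manifold retracts onto the lenses consisting of a single point (Proposition \ref{prop:retract}), and that lets us steer a flow through all lenses at once. The second difficulty is topological. The family of decompositions yields a smooth bundle over $S^{n+1}$ whose fibre has the homotopy type of a sphere, and we need to know that its spherical fibration is stably linear (Theorem \ref{thm:linear}). Obstructions to the existence of such bundles come from \cite{BW,DWW} (see also \cite{KW}), and the question is closely related to the injectivity of the Hatcher--Waldhausen map, proved at the prime $2$ in low degrees in \cite{Rognes}. We give a direct proof in all degrees. The invariant we use is a finite stage of the cyclotomic trace of \cite{BHM}, and we evaluate it through a logarithm on the Burnside ring, similar to the logarithms of Oliver and Taylor \cite{Oliver} and of Rezk \cite{Rezk}.

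Section \ref{sec:prelim} collects what we need from Finsler geometry. Lenses are studied in Section \ref{sec:lenses} and used in Section \ref{sec:flows} to build the decompositions. Sections \ref{sec:burnside} and \ref{sec:fibrations} are purely topological and can be read independently of the earlier ones. The two parts are joined in Section \ref{sec:main}.

\section{Preliminaries on pinched Finsler metrics}
\label{sec:prelim}

\begin{defi}
A \emph{reversible Finsler metric} on a smooth manifold $M$ is a function $F\colon TM\lra[0,\infty)$, smooth and positive away from the zero section, such that $F(\lambda v)=|\lambda|F(v)$ for all $\lambda\in\R$ and the fibrewise Hessian $g_v$ of $F^2/2$ is positive definite at every $v\ne0$.
\end{defi}

We refer to \cite{BCS} for geodesics, parallel transport, the flag curvature $K$ and the second variation of length. For a reversible metric the distance $d$ is symmetric, and a geodesic traversed backwards is a geodesic. Our starting point is the following known result.

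\begin{thm}[\cite{Dazord,Rademacher}]\label{thm:top}
Let $(M,F)$ be a compact, simply connected, reversible Finsler manifold of dimension $n\ge3$ with $1/4<K\le1$. Then its injectivity radius is at least $\pi$, and $M$ is a homotopy sphere.
\end{thm}

Until the end of Section \ref{sec:flows}, $(M,F)$ is as in this theorem. Put $\delta=\min K>1/4$ and fix $r$ with
\[
\frac{\pi}{2\sqrt\delta}\ <\ r\ <\ \pi.
\]
We write $d_p=d(p,\cdot)$ and
\[
B_p=\{d_p\le r\},\qquad N_p=\{d_p=r\},\qquad E_p=\{d_p\ge r\}.
\]
The function $d$ is smooth where $0<d<\pi$. There we denote by $\nabla d_p(y)$ the unit velocity at $y$ of the minimal geodesic from $p$, so that $\dd d_p=g_{\nabla d_p}(\nabla d_p,\cdot)$. The Legendre map $v\mapsto g_v(v,\cdot)$ is a bijection commuting with real scalars. Hence $\dd d_p$ is a positive multiple of $\dd d_q$ only where $\nabla d_p=\nabla d_q$, and a negative multiple only where $\nabla d_p=-\nabla d_q$. Each $N_p$ is a smoothly embedded sphere. By the topological Poincar\'e conjecture and the generalized Schoenflies theorem, $E_p$ is homeomorphic to a closed disc.

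\begin{lemma}\label{lem:tangent}
Let $p\neq q$ and suppose that $N_p$ and $N_q$ are tangent at $y$. Then $\nabla d_p(y)=-\nabla d_q(y)$. Moreover, $y$ is a critical point of $d_p+d_q$, and the Hessian of this function is negative definite on $T_yN_p$.
\end{lemma}

\begin{proof}
Since $p=\exp_y(-r\nabla d_p)$ and $q=\exp_y(-r\nabla d_q)$, the two gradients are different, hence opposite. Thus $y$ is a critical point of $d_p+d_q$, and it is the midpoint of a unit speed geodesic $\gamma\colon[0,2r]\lra M$ from $p$ to $q$. A nonzero $w\in T_yN_p$ is $g_{\dot\gamma}$-orthogonal to $\dot\gamma(r)$. Let $W$ be its parallel extension, and let $\gamma_s$ be a variation with fixed endpoints and variation field $\sin(\pi t/2r)W(t)$. The length $L(s)$ of $\gamma_s$ satisfies
\[
L''(0)\ \le\ r\Big(\frac{\pi^2}{4r^2}-\delta\Big)g_{\dot\gamma}(w,w)\ <\ 0.
\]
It remains to note that $(d_p+d_q)(\gamma_s(r))\le L(s)$, with equality at $s=0$.
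\end{proof}

\section{Lenses}
\label{sec:lenses}

\begin{defi}
Let $p\ne q$. A \emph{lens} of $(p,q)$ is a connected component $\Lambda$ of $E_p\cap E_q$. Its \emph{faces} are $\Lambda\cap N_p$ and $\Lambda\cap N_q$.
\end{defi}

We shall consider all lenses simultaneously. Put
\begin{align*}
\cC&=\{(p,q)\in M\times M: p\ne q\},\\
\cT&=\{(p,q,y)\in\cC\times M: y\in E_p\cap E_q\},\\
\cS&=\{(\exp_y(-rv),\exp_y(rv),y): v\in T_yM,\ F(v)=1\}\ \subset\ \cT.
\end{align*}
The set $\cT$ is a submanifold with corners of $\cC\times M$, of codimension zero, as one sees by varying $p$ and $q$ separately. By Lemma \ref{lem:tangent}, $\cS$ consists of the triples for which $N_p$ and $N_q$ are tangent at $y$. Let $\cP$ be the set of triples $(p,q,\Lambda)$, where $\Lambda$ is a lens of $(p,q)$, topologized as a quotient of $\cT$.

\begin{prop}\label{prop:manifold}
The space $\cP$ is a smooth manifold with boundary, and the map $\cT\lra\cP$ is proper. Furthermore:
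\begin{itemize}
\item[(i)] $\partial\cP$ consists of the lenses which are single points, and its preimage $\cS$ is mapped homeomorphically onto it,
\item[(ii)] over the interior of $\cP$, the map $\cT\lra\cP$ is a smooth bundle of compact manifolds with corners, with local trivializations preserving the two faces,
\item[(iii)] the interior points of $\cP$ near $\partial\cP$ are lenses homeomorphic to a disc.
\end{itemize}
\end{prop}

\begin{proof}
Let $(p_0,q_0,y_0)\in\cS$. For $(p,q)$ near $(p_0,q_0)$ consider, near $y_0$, the functions
\[
t=\tfrac12(d_p-d_q),\qquad h=\tfrac12(d_p+d_q)-r,
\]
in terms of which $E_p\cap E_q=\{h\ge|t|\}$. The function $t$ is a submersion. By Lemma \ref{lem:tangent} and the Morse lemma with parameters $(p,q,t)$, it can be completed to coordinates $(t,z)\in\R\times\R^{n-1}$, depending smoothly on $(p,q)$, in which
\[
h\ =\ a(p,q,t)-|z|^2.
\]
Here $a=\partial_ta=0$ at $(p_0,q_0,0)$. Put $s(p,q)=a(p,q,0)$. As $y_0$ is a critical point of $h$, the differential of $s$ at $(p_0,q_0)$ is that of $\frac12(d(p,y_0)+d(q,y_0))$, which is nonzero.

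Choose a small box $\{|t|\le\varepsilon^2,\ |z|\le\varepsilon\}$ and a neighbourhood of $(p_0,q_0)$ on which $|\partial_ta|<1/2$ and $|s|<\varepsilon^2/2$. The function $a-|t|$ increases for $t<0$, decreases for $t>0$, and is at most $s-|t|/2$. Hence the set $\{|z|^2\le a-|t|\}$ misses the boundary of the box. It is empty for $s<0$, a point for $s=0$, and a topological disc for $s>0$. For $s=0$ the point lies on both spheres and is isolated in $E_p\cap E_q$, so it is a point of tangency. For $s>0$ the two spheres meet transversally in the box, along $\{t=0,\ |z|^2=s\}$.

Now let $(p_0,q_0)\in\cC$ be arbitrary. We have seen that the points of tangency are isolated in the compact set $E_{p_0}\cap E_{q_0}$. The rest of this set is a manifold with corners, so there are finitely many lenses. Along a lens which is not a point, the projection $\cT\lra\cC$ is a submersion on every stratum. By Ehresmann's theorem such a lens persists for nearby $(p,q)$ and moves by an isotopy preserving its faces. By compactness, nearby pairs have no lenses other than those just described. Over a small neighbourhood $U$ of $(p_0,q_0)$, the space $\cP$ is therefore a finite disjoint union of copies of $U$ and of sets of the form $\{s\ge0\}\subset U$. These give charts for $\cP$, and all the assertions follow.
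\end{proof}

\begin{prop}\label{prop:retract}
The inclusion $\partial\cP\lra\cP$ is a homotopy equivalence.
\end{prop}

\begin{proof}
Since $d$ is symmetric, the map $\cT\lra M$, $(p,q,y)\mapsto y$, is a fibre bundle whose fibre is the space of ordered pairs of distinct points of $E_y$. Identify $N_y$ with $S^{n-1}$ so that $\exp_y(rv)$ and $\exp_y(-rv)$ are antipodal, and extend this identification to a homeomorphism $E_y\cong D^n$ by coning. The fibre of $\cS$ then becomes the set of antipodal pairs on $\partial D^n$. Its inclusion in the space of all pairs of distinct points of $D^n$ is a homotopy equivalence. Consequently $\cS\lra\cT$ is a homotopy equivalence.

In particular $\cT$ is connected, and hence so are $\cP$ and its interior. By Proposition \ref{prop:manifold}, every lens is then a point or a disc. A proper surjection between manifolds whose fibres are contractible and locally contractible is a homotopy equivalence \cite{Smale}. Thus $\cT\lra\cP$ is one, and so is the composite $\partial\cP\cong\cS\lra\cT\lra\cP$.
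\end{proof}

\section{Flows between distant points}
\label{sec:flows}

\begin{defi}
A vector field $X$ on a lens $\Lambda$ of $(p,q)$ is \emph{transient} if $\dd d_p(X)>0$ on $\Lambda\cap N_p$, $\dd d_q(X)<0$ on $\Lambda\cap N_q$, and no trajectory of $X$ stays in $\Lambda$ for an unbounded interval of time.
\end{defi}

This property is preserved by diffeomorphisms of lenses that respect the two faces.

\begin{lemma}\label{lem:transient}
There is a smooth field $X(p,q,y)\in T_yM$ on $\cT$ which is transient on every lens and satisfies $X(q,p,y)=-X(p,q,y)$.
\end{lemma}

\begin{proof}
The field $X^0=\nabla d_p-\nabla d_q$ is defined near $\cS$, and on $\cS$ it satisfies $\dd d_p(X^0)=2=-\dd d_q(X^0)$. By properness, there is a neighbourhood $U$ of $\partial\cP$ such that $\dd d_p(X^0)>0>\dd d_q(X^0)$ on the whole of each lens in $U$. On these lenses $X^0$ is transient.

Interchanging $p$ and $q$ defines a free involution $\iota$ of $\cP$ and of $\cT$. By Proposition \ref{prop:retract}, the manifold $\cP/\iota$ deformation retracts to its boundary. Using a collar and lifting, we obtain a smooth $\iota$-equivariant homotopy of self-maps of the interior of $\cP$, stationary near $\partial\cP$, from the identity to a map $\rho$ with values in $U$. Choose an $\iota$-invariant connection, tangent to the faces, on the bundle of Proposition \ref{prop:manifold}(ii). Parallel transport along the homotopy gives face-preserving diffeomorphisms $\Lambda\lra\rho(\Lambda)$, equal to the identity for $\Lambda$ near $\partial\cP$. We define $X$ by pulling back $X^0$ by these diffeomorphisms. It coincides with $X^0$ near $\cS$, and so extends smoothly to all of $\cT$.
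\end{proof}

Fix an auxiliary Riemannian metric on $M$, and let $R_p$ be the Euler vector field of its normal coordinates at $p$. Put $\cW=\{(p,q): d(p,q)>r\}$.

\begin{prop}\label{prop:flow}
There is a smooth family of vector fields $X_{p,q}$ on $M$, for $(p,q)\in\cW$, such that $X_{q,p}=-X_{p,q}$, $X_{p,q}=R_p$ near $p$, and every trajectory of $X_{p,q}$ other than $p$ and $q$ runs from $p$ to $q$.
\end{prop}

\begin{proof}
We look for a family $X$ satisfying the following convex conditions:
\begin{itemize}
\item[(a)] $\dd d_p(X)>0$ on $B_p\setminus\{p\}$ and $\dd d_q(X)<0$ on $B_q\setminus\{q\}$,
\item[(b)] on $E_p\cap E_q$, $X$ is the field of Lemma \ref{lem:transient},
\item[(c)] $X=R_p$ near $p$ and $X=-R_q$ near $q$.
\end{itemize}
They can be met near any $(p,q,y)\in\cW\times M$. If $y\in E_p\cap E_q$, any smooth extension of the field in (b) will do. If $y\in B_p\cap B_q$, then $\nabla d_p(y)\ne\nabla d_q(y)$; otherwise $p$ and $q$ would lie on one geodesic of length $r$ issuing from $y$, whereas $d(p,q)>r$. So $\dd d_p$ is not a positive multiple of $\dd d_q$, and the two inequalities in (a) are compatible. In normal coordinates at $p$ we have $\nabla d_p(y)=y/F_p(y)+O(|y|)$, so that $\dd d_p(R_p)=F_p(y)+O(|y|^2)>0$ for small $y\ne0$, and likewise at $q$. At the remaining points only one inequality is required. We patch the local solutions with a partition of unity, and then replace $X_{p,q}$ by $\frac12(X_{p,q}-X_{q,p})$.

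By (a), a trajectory other than $p$ eventually enters $E_p$ and stays there. It cannot also stay in $E_q$ from then on, for it would remain in a single lens. Hence it enters $B_q$, where $d_q$ decreases to zero along it. The behaviour in negative time follows by interchanging $p$ and $q$.
\end{proof}

Following \cite{Weiss}, we say that a homotopy $n$-sphere has \emph{Morse perfection at least $n$} if it carries a smooth family of Morse functions $f_e$, for $e\in S^n$, each with exactly two critical points, such that $f_{-e}=-f_e$. We write $D(\zeta)$ and $S(\zeta)$ for the disc and sphere bundles of a vector bundle $\zeta$.

\begin{cor}\label{cor:discs}
Let $(M,F)$ be as in Theorem \ref{thm:top}.
\begin{itemize}
\item[(i)] As a smooth bundle over its first factor, $M\times M$ is the union of a fibrewise tubular neighbourhood $D(TM)$ of the diagonal and of a linear disc bundle $D(\zeta)$, glued along their boundaries.
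\item[(ii)] $M$ has Morse perfection at least $n$.
\end{itemize}
\end{cor}

\begin{proof}
The flow of $X_{p,q}$ extends the normal coordinates to diffeomorphisms $T_pM\cong M\setminus\{q\}$ and $T_qM\cong M\setminus\{p\}$, depending smoothly on $(p,q)$. Let $\varrho_p$ and $\varrho_q$ be the Euclidean norms in these charts, so that $X_{p,q}\varrho_p=\varrho_p$ and $X_{p,q}\varrho_q=-\varrho_q$.

The first projection $\cW\lra M$ is a bundle with contractible fibres, and so has a smooth section $p\mapsto(p,q(p))$. The sets $\{\varrho_p\le1\}$ form $D(TM)$. The set $\{\varrho_p\ge1\}\cup\{q\}$ is a compact domain in $T_qM$ whose boundary meets each ray once and transversally. Radial rescaling identifies these domains with $D(\zeta)$, where $\zeta=q^*TM$. This proves (i).

The space $\cW\simeq M$ is $(n-1)$-connected, so there is a smooth map $S^n\lra\cW$ taking the antipodal map to the interchange of $p$ and $q$. Choose $c$ so large that $\{\varrho_p^2<c\}$ and $\{\varrho_q^2<c\}$ cover $M$ for all $(p,q)$ in its image. Let $\psi$ be smooth and nondecreasing, equal to the identity on $[0,c]$ and constant near infinity. The function $\psi(\varrho_p^2)-\psi(\varrho_q^2)$ is smooth on $M$, has nondegenerate critical points at $p$ and $q$, and has positive derivative along $X_{p,q}$ elsewhere. It changes sign when $p$ and $q$ are interchanged, which proves (ii).
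\end{proof}

\section{Power maps, necklaces, and the Burnside ring}
\label{sec:burnside}

Let $\Sp$ be the sphere spectrum and $SG$ the degree one component of $\Omega^\infty\Sp$, so that $\pi_nSG=\pi_n^s$ for $n>0$. The subgroup $\im J$ is the image of $\pi_nSO$, and is also the kernel of $\pi_nSG\lra\pi_n(G/O)$. Throughout this section $\ell$ is a prime, $N>1$ is a power of $\ell$, and $C_N$ is the subgroup of order $N$ of the circle group $\T$.

Let $\mathbf R_N$ be the fixed point spectrum of the $C_N$-equivariant sphere. Thus $\Omega^\infty\mathbf R_N$ is the colimit of the spaces of pointed $C_N$-maps $S^V\lra S^V$, where $V$ may be taken to run over the complex representations of $\T$. The Segal--tom Dieck splitting reads
\begin{equation}\label{eq:split}
\mathbf R_N\ \simeq\ \Sigma^\infty(BC_N)_+\ \vee\ \mathbf R_{N/\ell},
\end{equation}
the second summand being inflated from $C_N/C_\ell$. It is equivariant for the circle $\T/C_N$, which acts on $\mathbf R_N$ by conjugation and on $BC_N=E\T/C_N$ by translation (see \cite[II.7, V.11]{LMS} and \cite[\S5]{BHM}). Let $w$ be the projection onto the first summand. We shall use the maps
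\[
P_N\colon SG\lra\Omega^\infty\mathbf R_N,\quad u\mapsto u^{\wedge N},\qquad\quad w_N=w\circ P_N,
\]
and the map $m_N\colon SG\lra\Omega^\infty\Sp$ obtained from $w_N$ by collapsing $BC_N$ to a point. Both $w_N$ and $m_N$ send $1$ to $0$.

These maps can be computed on the classifying space of a finite $\ell$-group $\Gamma$. Let $A(\Gamma)$ be the Burnside ring and $I(\Gamma)$ its augmentation ideal. An element $X\in A(\Gamma)$ is determined by its marks $X_H$, for $H\le\Gamma$, and is represented by a $\Gamma$-map $u\colon S^V\lra S^V$ with $\deg u^H=X_H$. The Segal conjecture \cite{Carlsson} identifies the profinite set $[B\Gamma,SG]$ with $1+I(\Gamma)\otimes\Z_\ell$. All the marks of an element of this set lie in $1+\ell\Z_\ell$.

Let $X\in1+I(\Gamma)$ be represented by $u$. The class of $u^{\wedge N}$ in $A(\Gamma\times C_N)$ is a sum $Y+Y'$, where $C_N$ acts freely on the orbits occurring in $Y$, and $C_\ell$ acts trivially on those occurring in $Y'$. Only $Y$ contributes to $w_N(X)$. The stabilizer of an orbit in $Y$ is the graph $H_\varphi$ of a homomorphism $\varphi\colon H\lra C_N$ with $H\le\Gamma$, and the contribution of that orbit is the stable map
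\begin{equation}\label{eq:transfer}
B\Gamma_+\xrightarrow{\ \text{transfer}\ }BH_+\xrightarrow{\ B\varphi\ }(BC_N)_+.
\end{equation}
In particular $m_N(X)=Y/C_N$. This is the virtual set of aperiodic necklaces of length $N$ with beads in $X$.

Its mark at $H$ is $N^{-1}\sum_\varphi Y_{H_\varphi}$, and $Y_{H_\varphi}$ is the difference between the degrees of $u^{\wedge N}$ on the fixed sets of $H_\varphi$ and of $H_\varphi C_\ell$. Writing characters additively, and $|\varphi|$ for the order of $\varphi$, we get
\begin{equation}\label{eq:marks}
m_N(X)_H\ =\ \frac1N\Big(X_H^{N}-X_H^{N/\ell}+\sum_{\varphi\ne0}\big(X_{\ker\varphi}^{N/|\varphi|}-X_{\ker\ell\varphi}^{N/|\varphi|}\big)\Big).
\end{equation}
By continuity this holds on all of $[B\Gamma,SG]$.

Call a spectrum \emph{$\ell$-finite} if its homotopy groups are finite $\ell$-groups and almost all of them vanish. The next lemma lets us pass from these computations to statements about $SG$ itself.

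\begin{lemma}\label{lem:detect}
For every $\ell$-finite spectrum $\bE$ there are a finite $\ell$-group $\Gamma$ and an element $\beta\in1+I(\Gamma)$ such that $\beta^*\colon\bE^0(SG)\lra\bE^0(B\Gamma)$ is injective.
\end{lemma}

\begin{proof}
The virtual $\Sigma_k$-sets $1+\{1,\dots,k\}-k$ define a homology equivalence $B\Sigma_\infty\lra SG$ \cite{BP}. All the groups $\bE^i(B\Sigma_k)$ are finite, so $\bE^0(SG)=\varprojlim\bE^0(B\Sigma_k)$. This group is finite because $SG$ has finite type, and hence it injects into some $\bE^0(B\Sigma_k)$. By the transfer, the latter injects into $\bE^0(B\Gamma)$ for a Sylow $\ell$-subgroup $\Gamma\le\Sigma_k$.
\end{proof}

\begin{lemma}\label{lem:push}
Fix an integer $k$ and a power $N_0$ of $\ell$. For all large $N$, the composite of $w_N$ with the map $\Sigma^\infty(BC_N)_+\lra\Sigma^\infty BC_{N_0}$ induced by $z\mapsto z^{N/N_0}$ vanishes on $\pi_iSG$ for $i\le k$.
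\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:detect} to the $k$-th Postnikov truncation of $\Sigma^\infty BC_{N_0}$. If $N\ge N_0|\Gamma|$, every $\varphi$ in \eqref{eq:transfer} becomes trivial in $C_{N_0}$. The composite is then null on $B\Gamma$, and so its truncation is null on $SG$.
\end{proof}

We also need Sullivan's splitting (see \cite[Chapter 5]{MM} and \cite[Chapter V]{May}). Localized at $\ell$, one has $G/O\simeq BSO\times C$. The factor $C=\operatorname{cok}J$ is the fibre of a map $e\colon G/O\lra BSO_\otimes$, it is simply connected, and its inclusion lifts to $SG$. On the universal cover of $SG$, the map $e$ agrees up to inversion with the unit map of $KO$. Projecting onto $C$ and lifting, we get a pointed map $\kappa\colon SG\lra SG$ with the following properties:
\begin{itemize}
\item[($\kappa1$)] the composite of $\kappa$ with the unit map $SG\lra BO_\otimes$ is null,
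\item[($\kappa2$)] if $n\ge2$ and $\alpha\in\pi_n^s$ is $\ell$-primary with zero image in $KO_n$, then $\kappa_*\alpha-\alpha\in\im J$.
\end{itemize}

\begin{prop}\label{prop:log}
Let $n\ge2$ and let $\alpha\in\pi_n^s$ be $\ell$-primary with zero image in $KO_n$. Suppose that, for all large $N$, $m_{N*}$ annihilates both $\alpha$ and the $\ell$-primary part of $\im J\subset\pi_n^s$. Then $\alpha\in\im J$.
\end{prop}

\begin{proof}
Define $\Phi_N\colon SG\lra SG$ by $\Phi_N(u)=u-m_N(u)$. By ($\kappa2$) and the hypothesis, $\Phi_{N*}$ fixes $\kappa_*\alpha$ for large $N$. Let $\bE$ be the $n$-th truncation of the mod $\ell^j$ reduction of the connective spectrum of $G/O$, with $j$ so large that the $\ell$-primary torsion of $\pi_n(G/O)$ injects into $\pi_n\bE$. Let $\omega\colon SG\lra G/O\lra\Omega^\infty\bE$ be the natural map. It suffices to find $k$ such that $\omega\circ\Phi_N^k\circ\kappa$ is null for all large $N$, since then $\kappa_*\alpha\in\im J$. Take $\Gamma$ and $\beta$ from Lemma \ref{lem:detect} and put $X=\kappa\circ\beta\in[B\Gamma,SG]$. We must show that
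\begin{equation}\label{eq:goal}
\omega(\Phi_N^k(X))\ =\ 0.
\end{equation}
By ($\kappa1$), the image of $X$ in the complex $K$-theory of $B\Gamma$ is $1$. This ring is the completed representation ring of $\Gamma$ \cite{Atiyah}, and the character of $X$ at $g$ is $X_{\langle g\rangle}$. Hence $X_H=1$ for every cyclic $H$.

As $N\to\infty$, the maps \eqref{eq:marks} converge uniformly on $[B\Gamma,SG]$ to the continuous map $\mathcal L$ given by
\[
\mathcal L(Y)_H\ =\ \Big(1-\frac1\ell\Big)\log Y_H+\sum_{0\neq\varphi\colon H\to\T}\frac{\log Y_{\ker\varphi}-\log Y_{\ker\ell\varphi}}{|\varphi|},
\]
where $\log$ is the $\ell$-adic logarithm. Only subgroups of $H$ occur on the right. If $H$ has $\ell^\nu-1$ characters of order $\ell$, the total coefficient of $\log Y_H$ is
\begin{equation}\label{eq:coefficient}
1-\frac1\ell-\frac{\ell^\nu-1}{\ell}\ =\ 1-\ell^{\nu-1},
\end{equation}
and $\nu\ge2$ when $H$ is not cyclic. Put $\Phi=\mathrm{id}-\mathcal L$. We claim that, for every $H$, the sequence $x_k=\Phi^k(X)_H$ converges to $1$ if $\ell$ is odd, and to $1$ or $-1$ if $\ell=2$.

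For cyclic $H$ the sequence is constantly $1$. Let $H$ be noncyclic and assume the claim for its proper subgroups. Since $\log(\pm1)=0$, \eqref{eq:coefficient} gives
\[
x_{k+1}\ =\ x_k-(1-\ell^{\nu-1})\log x_k-b_k,\qquad b_k\to0.
\]
Write $x_k=\varepsilon_k(1+z_k)$, where $\varepsilon_k=1$ and $z_k\in\ell\Z_\ell$ if $\ell$ is odd, while $\varepsilon_k=\pm1$ and $z_k\in4\Z_2$ if $\ell=2$. In both cases $\log x_k\equiv z_k$ modulo $\ell z_k$, and therefore
\[
|x_{k+1}-\varepsilon_k|_\ell\ \le\ \max\big\{\ell^{-1}|x_k-\varepsilon_k|_\ell,\ |b_k|_\ell\big\}.
\]
It follows that $\varepsilon_k$ is eventually constant and that $x_k$ converges to it, as claimed.

Let $X^\infty=\lim\Phi^k(X)\in[B\Gamma,SG]$. If $\ell$ is odd, $X^\infty=1$. If $\ell=2$, then $X^\infty$ has integer marks. As $A(\Gamma)$ has $2$-power index in the ring of integer-valued functions on conjugacy classes of subgroups, $X^\infty$ lies in $A(\Gamma)$, where it is a unit. By Tornehave's theorem \cite{Yalcin}, every unit in the Burnside ring of a $2$-group has marks $(-1)^{\dim V^H}$ for some real representation $V$. So $X^\infty$ is the class of the linear map $-1\colon S^V\lra S^V$, with $\dim V$ even, and it factors through $SO$. In either case $\omega(X^\infty)=0$.

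Finally, $\omega$ is locally constant on $[B\Gamma,SG]$, because it depends only on the restriction to a finite skeleton. Choose $k$ with $\omega(\Phi^k(X))=0$. Since $\Phi_N^k(X)\to\Phi^k(X)$ as $N\to\infty$, we obtain \eqref{eq:goal}.
\end{proof}

\section{Spherical fibrations with smooth fibres}
\label{sec:fibrations}

By clutching, $\pi_nSG=\pi_n^s$ classifies stable spherical fibrations over $B=S^{n+1}$. In this section $n\ge3$.

\begin{defi}
A class $\alpha\in\pi_n^s$ is \emph{smoothable} if it classifies a smooth bundle $Z\lra B$ whose fibre is a compact manifold, possibly with boundary, homotopy equivalent to a sphere.
\end{defi}

Every element of $\im J$ is smoothable, and we are going to prove the converse. We first normalize $Z$. After a fibrewise embedding and thickening, we may assume that $Z$ has codimension zero in the interior of a trivial disc bundle $D$. Then
\[
(D\times[-2,-1])\ \cup\ (Z\times[-1,1])\ \cup\ (D\times[1,2]),
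\]
with corners rounded, is a smooth model for the fibrewise suspension of $Z$. We may therefore assume that the fibre is homotopy equivalent to $S^m$, with $m$ even and large, and that $Z$ has a section in its interior. As a fibrewise pointed space, $Z$ is then equivalent to the fibration clutched by a map $u\colon S^n\lra\Omega^mS^m$ representing $\alpha$.

We use traces of fibrewise equivariant self-maps, which lie in the ring
\[
[B_+,\mathbf R_N]\ =\ \pi_0\mathbf R_N\oplus\pi_{n+1}\mathbf R_N,
\]
whose second summand has square zero. Traces are fibre homotopy invariant, additive on cofibration sequences, and preserved by smash powers. For bundles of compact ENRs they agree with the fixed point index, which depends only on a neighbourhood of the fixed set (see \cite{DP}, \cite[Chapter III]{LMS} and \cite[Chapter 15]{MS}). The nonequivariant trace of the identity of $Z$ is the Becker--Gottlieb class, which we write as $\chi(Z)=2+\chi'$ with $\chi'\in\pi_{n+1}^s$.

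\begin{prop}\label{prop:necklace}
If $\alpha$ is smoothable, then the $\ell$-primary part of $m_{N*}\alpha$ is zero for all large powers $N$ of $\ell$.
\end{prop}

\begin{proof}
Let $Y=Z^{\wedge N}$ be the fibrewise smash power. The generator $\tau=e^{2\pi i/N}$ acts on $Y$ by a cyclic permutation, which is a $C_N$-map because $C_N$ is abelian. We compute its trace in two ways.

The first computation uses the smooth structure. We have $Y=Z^N/A$, where $Z^N$ is the fibrewise product and $A$ is the fat wedge. The fixed set of $\tau$ in $Z^N$ is the diagonal. Choose a fibrewise Riemannian metric which is a product near the boundary, so that the fibres are locally convex. A point near the diagonal can be written as $(\exp_cv_1,\dots,\exp_cv_N)$, where $c$ is its centre of mass and $\sum v_i=0$. The maps
\[
(c;v_1,\dots,v_N)\ \longmapsto\ (c;sv_N,sv_1,\dots,sv_{N-1}),\qquad 0\le s\le1,
\]
are equivariant, and each has exactly the diagonal as its fixed set. They join $\tau$ to a retraction onto the diagonal, so the index of $\tau$ on $Z^N$ is $\chi(Z)$, with trivial $C_N$-action. In each fibre of $A$ the only fixed point is the base point. Near it $A$ is a cone, and the homotopy $s\tau$ shows that the index is $1$. Hence $\tr(\tau|Y)=\chi(Z)-1$ is inflated from the trivial group, and
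\begin{equation}\label{eq:first}
w(\tr(\tau|Y))\ =\ 0.
\end{equation}

The second computation uses only the fibre homotopy type. For a spectrum with a circle action, let $\partial\colon\pi_i\lra\pi_{i+1}$ be the operator induced by the stable summand $S^1$ of $S^1_+$. The fibration $Y$ has fibre $S^V$, where $V=\R^m\otimes\R[C_N]$, and it is clutched by $U=u^{\wedge N}$. Put $a=P_{N*}\alpha\in\pi_n\mathbf R_N$. As $m$ is even, the action on $V$ extends to $\T$, and $\tau_s=e^{2\pi is/N}$, for $0\le s\le1$, is a path of $C_N$-maps from the identity to $\tau$. It deforms $\tau$ to the identity over each hemisphere of $B$. Over a point $b$ of the equator, the two deformations differ by the loop
\[
s\ \longmapsto\ (\tau_sU_b\tau_s^{-1})\,U_b^{-1}.
\]
The first factor is the orbit of $U_b$ under $\T/C_N$, so its class over $S^n\times S^1$ is $1+a+\partial a$. The class of the product is therefore $1+\partial a$. Thus $\tau$ acts stably on $Y$ as the scalar $1\pm\partial a$. The trace of the identity of $Y$ is $P_N(\chi(Z)-1)=1+P_{N*}\chi'$, and so
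\[
\tr(\tau|Y)\ =\ 1+P_{N*}\chi'\pm\partial a.
\]
Together with \eqref{eq:first} and the equivariance of \eqref{eq:split}, this gives
\begin{equation}\label{eq:relation}
\partial(w_{N*}\alpha)\ =\ \pm\,w_{N*}\chi'\qquad\text{in }\pi_{n+1}\Sigma^\infty(BC_N)_+.
\end{equation}

Let $\lambda\colon S^1\lra BC_{N_0}$ be the generating loop. We claim that, for a large enough power $N_0$ of $\ell$, multiplication by $\lambda$ embeds the $\ell$-primary part of $\pi_n^s$ in $\pi_{n+1}\Sigma^\infty BC_{N_0}$. Indeed, let $\bE$ be the $(n+1)$-st truncation of $\Sigma\Sp/\ell^j$, with $j$ so large that the natural map $\Sigma\Sp\lra\bE$ is injective on that part. The map $\varinjlim_{N_0}H^*(BC_{N_0};\mathbb F_\ell)\lra H^*(S^1;\mathbb F_\ell)$ is an isomorphism, so the same holds in $\bE$-cohomology. Hence $\Sigma\Sp\lra\bE$ factors through $\lambda$ for some $N_0$, which proves the claim.

Fix such an $N_0$ and push \eqref{eq:relation} forward along $BC_N\lra BC_{N_0}$, a map compatible with the circle actions. Let $N$ be large. By Lemma \ref{lem:push}, the image of $w_{N*}\alpha$ is $m_{N*}\alpha$ times the class of the base point, whose orbit is $\lambda$. By the same lemma, the right-hand side of \eqref{eq:relation} vanishes in $\pi_{n+1}\Sigma^\infty BC_{N_0}$. Therefore $(m_{N*}\alpha)\cdot\lambda=0$, and the claim finishes the proof.
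\end{proof}

The classes detected by real $K$-theory require a separate argument, which follows the one used for $\eta^2$ in \cite{BW}.

\begin{lemma}\label{lem:KO}
If $\alpha$ is smoothable, then its image $\bar\alpha\in KO_n$ is zero.
\end{lemma}

\begin{proof}
As $\alpha$ has finite order, we may assume that $n\equiv1$ or $2$ modulo $8$. We use two facts about $\chi(Z)$. First, $\chi'=\eta\alpha$, where $\eta$ is the Hopf map \cite{BW}. Second, by the Riemann--Roch theorem for smooth bundles \cite{DWW}, the unit map $\Sp\lra K(\Z)$ of algebraic $K$-theory sends $\chi(Z)$ to the alternating sum of the classes of the fibrewise homology local systems. These are free and constant, so $\eta\alpha$ maps to zero in $K_{n+1}(\Z)$. If $n\equiv1$, we apply the ring map $K(\Z)\lra KO$ and get $\eta\bar\alpha=0$, whence $\bar\alpha=0$.

If $n\equiv2$, lift $\eta$ to $\tilde\eta\in\pi_2(\Sp;\Q/\Z)$. The group $K_{n+2}(\Z)$ is torsion \cite{Borel}, so the Bockstein $K_{n+2}(\Z;\Q/\Z)\lra K_{n+1}(\Z)$ is injective. Hence $\alpha\tilde\eta$ maps to zero in $K_{n+2}(\Z;\Q/\Z)$, and $\bar\alpha\tilde\eta=0$ in $\pi_{n+2}(KO;\Q/\Z)$. On the other hand, $\eta^2\tilde\eta\in\pi_4(KO;\Q/\Z)=\Q/\Z$ is the real $e$-invariant of $\eta^3$, which is $1/2$ \cite{Adams}. The generator of $KO_n$ is $\eta^2$ times a power of the Bott class, so again $\bar\alpha=0$.
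\end{proof}

\begin{thm}\label{thm:linear}
For $n\ge3$, every smoothable element of $\pi_n^s$ lies in $\im J$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:necklace} to the given element and to the finitely many elements of $\im J$. By Lemma \ref{lem:KO}, each primary component of the given element then satisfies the hypotheses of Proposition \ref{prop:log}.
\end{proof}

\section{The differentiable sphere theorem for Finsler metrics}
\label{sec:main}

We recall three facts from \cite{KM}. A homotopy $n$-sphere $M$ admits a framing $TM\oplus\R\cong M\times\R^{n+1}$, which defines a class $[M]\in\pi_n^s$. If this class lies in $\im J$, then $M$ bounds a parallelizable manifold. For $n\ge5$, the homotopy spheres which do so form a subgroup $bP_{n+1}$ of the group $\Theta_n$ of all homotopy spheres; it is zero for $n$ even, and has order at most two, generated by the Kervaire sphere, for $n\equiv1\pmod4$. The link with the preceding section is the following.

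\begin{prop}\label{prop:bundle}
Let $M$ be a framed homotopy sphere of dimension $n\ge3$ for which $M\times M$ decomposes as in Corollary \ref{cor:discs}{\rm(i)}. Then one of $\pm[M]$ is smoothable.
\end{prop}

\begin{proof}
We compare two smooth bundles over $M$, namely $M\times M$ and $S(TM\oplus\R)$, after multiplying both by a disc $D^k$ with $k$ large. Each is then the union of a linear disc bundle of rank $n+k$ and of the same bundle of $n$-handles, $D(TM)\times D^k$. In the second bundle, $D(TM)$ is the hemisphere around the section $(0,1)$.

The framing trivializes both vertical tangent bundles. The two trivializations agree along the centres of the handles, and hence agree up to homotopy on the handles. Along the centres of the two disc bundles, they identify each disc bundle with $M\times D^{n+k}$. The attaching maps become fibrewise embeddings
\[
S(TM)\times D^k\ \lra\ M\times S^{n+k-1},
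\]
whose derivatives, completed by the normal direction, both carry the trivialization of the handle to the standard one up to homotopy. By general position their restrictions to $S(TM)\times\{0\}$ are fibrewise isotopic. After such an isotopy, by uniqueness of tubular neighbourhoods, they differ by a map $S(TM)\lra O(k)$. This map is stably null by the condition on the derivatives, and hence null, since $k$ is large. So the attaching maps are fibrewise isotopic. Using the framing to write $S(TM\oplus\R)=M\times S^n$, we obtain a smooth family of diffeomorphisms
\[
\Psi_p\colon M\times D^k\lra S^n\times D^k,\qquad p\in M,
\]
which match the handles and match the complementary discs.

The underlying map $M\times M\lra S^n$ is therefore homotopic to the collapse onto a tubular neighbourhood of the diagonal, followed by the framing. In other words, it represents the class $\Delta\in\pi^n(M\times M)$ of the diagonal in stable cohomotopy. Let $x\in\pi^n(M)$ be the class of degree one, and let $x_1,x_2$ be its pullbacks from the two factors. Then
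\[
\Delta\ =\ \pm x_1+x_2+\alpha\,x_1x_2
\]
for some $\alpha\in\pi_n^s$. Integration over the second factor, using its framing, sends $\Delta$ and $x_2$ to $1$, and sends $1$ to $[M]$. Hence $\alpha=\pm[M]$.

Finally, fix $p_0\in M$. The map $p\mapsto\Psi_p\Psi_{p_0}^{-1}$ from $M\simeq S^n$ to $\mathrm{Diff}(S^n\times D^k)$ clutches a smooth bundle over $S^{n+1}$. The stable class of a family $S^n\times S^n\lra S^n$ of homotopy equivalences is, up to sign, its component on the top cell. So this bundle is classified by $\pm\alpha$.
\end{proof}

All the pieces of the main theorem are now in place.

\begin{thm}\label{thm:main}
Let $(M,F)$ be a compact, simply connected, reversible Finsler manifold of dimension $n\ge2$ whose flag curvature satisfies $1/4<K\le1$. Then $M$ is a homotopy sphere which bounds a parallelizable manifold. Moreover:
\begin{itemize}
\item[(a)] if $n$ is even or $n\le5$, then $M$ is diffeomorphic to the standard sphere,
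\item[(b)] if $n\equiv1\pmod4$, then $M$ is diffeomorphic to the standard sphere or to the Kervaire sphere,
\item[(c)] if $n\equiv3\pmod4$, then $M$ has odd order in $\Theta_n$.
\end{itemize}
\end{thm}

\begin{proof}
The case $n=2$ is clear. For $n\ge3$, $M$ is a homotopy sphere by Theorem \ref{thm:top}, and by Corollary \ref{cor:discs}(i) it is the union of two smooth discs glued along their boundaries. For $n=3,4$ such a manifold is a standard sphere, since every diffeomorphism of $S^2$ or $S^3$ extends over the disc (see \cite{Cerf}).

Let $n\ge5$. By Proposition \ref{prop:bundle} and Theorem \ref{thm:linear}, $[M]\in\im J$, so $M\in bP_{n+1}$. Together with $\Theta_5=0$, this gives (a) and (b). For (c) we use the theorem of Weiss \cite{Weiss} that an element of $bP_{4m}$ of even order has Morse perfection less than $4m-1$. By Corollary \ref{cor:discs}(ii), $M$ is not such an element.
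\end{proof}

\section{Concluding Remarks}

Theorem \ref{thm:main} determines the diffeomorphism type of every compact, simply connected, reversible Finsler manifold of even dimension with $1/4<K\le1$. The strict inequality cannot be relaxed, as the complex projective spaces show. The conclusion is also complete in the odd dimensions where $bP_{n+1}=0$; for instance, it excludes the two exotic spheres of dimension $13$. The metric entered only through Theorem \ref{thm:top}, the symmetry of the distance, and the second variation along single geodesics (Lemma \ref{lem:tangent}), which is why no bound on the Cartan tensor was needed. We have not decided whether an exotic Kervaire sphere, or a nontrivial element of odd order in $bP_{4m}$, can carry a quarter-pinched reversible Finsler metric; by \cite{BS}, such a metric could not be Riemannian. Nor have we treated non-reversible metrics, for which the injectivity radius estimate of \cite{Rademacher} does not provide the large embedded balls used here.

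\end{document}
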